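\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}

\title{On the number of twists with a rational point of small height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, outside a set of $d$ of logarithmic density zero, the nontorsion rational points on the quadratic twist by $d$ of a given elliptic curve have canonical height greater than $(\log d)^{2-\epsilon}$. The same bound holds for the regulator of $\Q(\sqrt d)$. We also obtain superlogarithmic lower bounds for almost all twists of any prime power order of an abelian variety, a case which includes the curves $y^2=x^3+dx$.
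\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a positive nonsquare integer $d$, let $\epsilon_d$ be the fundamental solution of the Pell equation
\[ x^2-dy^2=1, \]
and let $\Reg_d\le\log\epsilon_d$ be the regulator of $\Q(\sqrt d)$. The work of Hooley \cite{Hoo} and Sarnak \cite{Sar} on class numbers suggests that $\Reg_d>d^{1/2-\epsilon}$ for almost all $d$, that is, for all $d$ outside a set of natural density zero. What is known is much weaker. The bound $\epsilon_d>d^{\theta}$ was proved for almost all $d$ by Hooley \cite{Hoo} when $\theta<3/2$, by Fouvry and Jouve \cite{FJ} when $\theta<7/4$, and by Reuss \cite{Reu} when $\theta<3$. Diao \cite[Corollary 1.4]{Dia} recently went past every power of $d$ by refining the approximate determinant method.

\begin{thmA}[Diao]
For almost all $d$, one has $\log\epsilon_d\gg(\log d)^{3/2}(\log\log d)^{-1/2}$.
\end{thmA}

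The question has a counterpart for elliptic curves. Fix $A,B\in\Z$ with $4A^3+27B^2\ne0$ and consider, for square-free $d\ge1$, the curve
\[ E_d: dy^2=x^3+Ax+B. \]
Let $\log\eta_d(A,B)$ be the least canonical height of a nontorsion point of $E_d(\Q)$, with the value $\infty$ if there is no such point. Le Boudec \cite[Conjecture 1]{LB1} made the following prediction.

\begin{conjA}[Le Boudec]
Let $\epsilon>0$. For almost all square-free $d$, one has $\log\eta_d(A,B)>d^{1/2-\epsilon}$.
\end{conjA}

The bound $\eta_d(A,B)\gg d^{1/8}$ holds for every $d$. Le Boudec \cite{LB1} proved that $\eta_d(A,B)>d^{1/4-\epsilon}$ and $\eta_d(-1,0)>d^{5/8-\epsilon}$ for almost all $d$ (see also \cite{LB2}). Petit \cite{Pet} studied, for small $\alpha>0$, the number $\mathcal N_\alpha(A,B;X)$ of square-free $d\le X$ with $\eta_d(A,B)\le d^{1/8+\alpha}$. This number is expected to be $X^{1/2+o(1)}$ for every $\alpha$, but for a general curve the results just quoted show that it is $o(X)$ only when $\alpha<1/8$.

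We say that a set $\mathcal E$ of positive integers has logarithmic density zero if the sum of $1/d$ over $d\in\mathcal E\cap[1,X]$ is $o(\log X)$. Our first two results are the following.

\begin{theorem}\label{thm1}
Let $\epsilon>0$. For all square-free $d$ outside a set of logarithmic density zero, one has
\[ \log\eta_d(A,B)>(\log d)^{2-\epsilon}. \]
\end{theorem}

\begin{theorem}\label{thm2}
Let $\epsilon>0$. For all nonsquare $d$ outside a set of logarithmic density zero, one has
\[ \Reg_d>(\log d)^{2-\epsilon}. \]
Moreover, $\Reg_d>(\log d)^{1.93}$ for almost all $d$.
\end{theorem}

Theorem \ref{thm1} is a special case of a statement about twists of any prime power order. Let $N>1$ be a power of a prime $p$, let $F$ be a number field containing a primitive $N$-th root of unity $\zeta$, and put $G=\Gal(\bar\Q/F)$. Let $\cA$ be an abelian variety over $F$ with a ring homomorphism $\Z[\zeta]\to\End_F(\cA)$. For $N=2$, this is no restriction on $F$ or $\cA$. Each integer $d\ge1$ defines a character $\chi_d(g)=g(d^{1/N})/d^{1/N}$ of $G$, and the group of rational points of the corresponding twist is
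\[ \cA_d(F)=\{P\in\cA(\bar\Q): gP=\chi_d(g)P\text{ for all }g\in G\}. \]
Let $\hat h$ be the canonical height attached to a symmetric ample line bundle on $\cA$, and set
\[ \varrho=p^{2/\varphi(N)},\qquad \gamma=\frac12+\frac{1-\log2}{6\log(3/2)}=0.6261\ldots \]

\begin{theorem}\label{thm3}
The set of $d\ge1$ for which $\cA_d(F)$ contains a nontorsion point $P$ with $\hat h(P)\le(\log d)^{1+\kappa}$ has
\begin{enumerate}
\item logarithmic density zero if $\kappa<\log\varrho/\log4$,
\item natural density zero if $\kappa<\gamma\log\varrho$.
\end{enumerate}
\end{theorem}

For $N=2$, part (1) contains Theorem \ref{thm1}, and part (2) shows that $\mathcal N_\alpha(A,B;X)=o(X)$ for every $\alpha$. For $N=4$, we find that almost all curves $y^2=x^3+dx$ have no nontorsion rational point of height below $(\log d)^{1.43}$. For $N=p$, the theorem applies to the Jacobians of the curves $dy^p=f(x)$.

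These results remain far from Conjecture A. The proof uses the many prime factors of a typical integer and congruences modulo a single prime, so it says nothing about prime twists or about the sextic twists $y^2=x^3+d$.

The idea is as follows. We take small points on $k$ twists whose parameters share many prime factors, including a large prime $\ell$, and divide them by a power of $1-\zeta$. This lowers their heights. Because of congruences between the characters $\chi_d$, the conjugates of the resulting point of $\cA^k$ are $\ell$-adically close to only $e^{o(k)}$ torsion points. We construct a multilinear form vanishing to high order at these torsion points. If the heights are too small, varying three prime factors of $d$ propagates the vanishing to larger and larger groups of torsion points, until the form must be zero.

Congruences among the twists in a multiplicative grid are the basis of Smith's work on Selmer groups \cite{Smi}, and Lemma \ref{lem:cube} is a relation of his type. The use of a ramified prime to bound heights on twists goes back to Silverman \cite{Sil}. We count vanishing conditions as in Roth's theorem \cite{Rot}, the extrapolation at division points is modelled on the Kummer descent of Baker and Stark \cite{BS}, and Lemma \ref{lem:kummer} adapts a standard argument of Kummer theory (see \cite{Rib}).

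\subsection*{Organization of the paper}
Section \ref{sec2} sets up a framework covering both abelian varieties and units, and gathers the tools we need. In Section \ref{sec3}, we prove a lower bound for the heights in a suitable configuration of twists. In Section \ref{sec4}, we find such a configuration in any set of positive upper density and deduce the theorems.

\section{Preliminaries}\label{sec2}

We use two standard results. The first is Siegel's lemma, in a form which follows from \cite[Theorem 2.9.19]{BG}. Here $h$ denotes the absolute logarithmic Weil height.

\begin{proposition}\label{prop:siegel}
Consider $m$ linear forms in $n$ unknowns over a number field $K$, with $n\ge2[K:\Q]m$. If each form has projective height at most $h_0$, then they have a common zero $c\in\Z^n\setminus\{0\}$ with $\log\max|c_i|\le h_0+\log n$.
\end{proposition}

The second is Hoeffding's inequality \cite{Hoe}. If $S$ is a sum of independent random variables taking values in intervals of lengths $c_i$, then each of the events $S\ge\mathbb E S+\lambda$ and $S\le\mathbb E S-\lambda$, where $\lambda>0$, has probability at most $\exp(-2\lambda^2/\sum c_i^2)$.

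\subsection{The two cases}

We work with a group $\cG$, written additively, and a map $f:\cG\to\mathbb P^t(\bar\Q)$ of one of two kinds.

\begin{itemize}
\item In the \emph{abelian case}, $\cG=\cA(\bar\Q)$, where $\cA\ne0$ has no abelian subvariety defined over $F$ and stable under $\zeta$ other than $0$ and $\cA$. The map $f$ is a projective embedding over $F$ whose image spans $\mathbb P^t$.
\item In the \emph{unit case}, $\cG$ is the group of all algebraic units in $\bar\Q\subset\mathbb C$. Here $F=\Q$, $N=2$, and $\zeta=-1$ acts by inversion. We take $f(z)=(1:z)$, $\hat h=h$ and $\varrho=2$.
\end{itemize}

In Sections \ref{sec2} and \ref{sec3}, implied constants depend only on these data. In both cases $h(f(P))\ll\hat h(P)+1$. We write $\pi=1-\zeta$ and
\[ \cG_d=\{P\in\cG: gP=\chi_d(g)P\text{ for all }g\in G\}. \]
For $i=u\varphi(N)+u'$ with $0\le u'<\varphi(N)$, we put $\varpi_i=p^u\pi^{u'}$. This is a generator of the ideal $\pi^i\Z[\zeta]$. If $\varphi(N)$ divides $n$, we have
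\begin{equation}\label{eq:div}
\hat h(\varpi_iR)\ll\varrho^{i-n}\,\hat h(\varpi_nR)\qquad(R\in\cG).
\end{equation}

We call a rational prime \emph{good} if it differs from $p$, is unramified in $F$ and, in the abelian case, if $\cA$ has good reduction above it and $f$ extends to the corresponding abelian scheme. All but finitely many primes are good. Let $v$ be a place of $\bar\Q$ above a good prime. Reduction modulo $v$ is a $\Z[\zeta]$-linear map on $\cG$, it is invariant under the inertia group of $v$, and it induces a bijection on points of $p$-power order. Points that are congruent modulo $v$ have congruent images under $f$.

For every good prime $r$, choose places $v_{r,\iota}$ of $\bar\Q$ above $r$, for $1\le\iota\le[F:\Q]$, so that each prime of $F$ above $r$ lies under at least one of them. Choose $\tau_{r,\iota}\in G$ in the inertia group of $v_{r,\iota}$ with $\chi_r(\tau_{r,\iota})=\zeta$. We abbreviate $v_r=v_{r,1}$ and $\tau_r=\tau_{r,1}$.

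\subsection{Lemmas concerning the Galois action}

\begin{lemma}\label{lem:red}
Let $r$ be a good prime and $P\in\cG_d$.
\begin{enumerate}
\item If $r\,\|\,d$, then $pP\equiv0\bmod v_r$.
\item Let $\tau\in G$ lie in an inertia group above $r$. Then $\tau$ fixes the points of $p$-power order. If $\chi_d(\tau)=1$, it also fixes every $R$ with $p^uR=P$ for some $u\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $P\equiv\tau_rP=\zeta P$, and $\pi$ divides $p$. In both statements of (2), the difference between the point and its image under $\tau$ has $p$-power order and reduces to zero.
\end{proof}

Let $F_0=F(\cG[p])$.

\begin{lemma}\label{lem:gen}
There is a finite set $\Sigma\subset G$ with the following property. Let $K\supset F_0$ be a finite Galois extension of $F$ with $[K:F_0]$ a power of $p$, and let $S$ be a set of good primes containing all those that ramify in $K$. Then $\Gal(K/F)$ is generated by $\Sigma$ and the $\tau_{r,\iota}$ with $r\in S$.
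\end{lemma}

\begin{proof}
Let $F_1$ be the maximal elementary abelian $p$-extension of $F_0$ unramified at all good primes. It is finite and Galois over $F$. Take $\Sigma$ mapping onto $\Gal(F_1/F)$, and let $G'\subset\Gal(K/F)$ be the subgroup generated by the listed elements.

For $r\in S$, the inertia group of $v_{r,\iota}$ in $\Gal(K/F)$ is a $p$-group, hence a quotient of the pro-$p$ part $\Z_p$ of tame inertia. It is generated by $\tau_{r,\iota}$, because $\chi_r(\tau_{r,\iota})$ has order $N$. Conjugating by $\Sigma$, we see that $G'$ contains an inertia group for each prime of $F_0$ above $S$.

The quotient of the Frattini quotient of $\Gal(K/F_0)$ by these inertia groups is a quotient of $\Gal(F_1/F_0)$, so it is covered by the elements of $\Sigma$ fixing $F_0$. Thus $G'\cap\Gal(K/F_0)$ maps onto the Frattini quotient, and $G'\supset\Gal(K/F_0)$. Since $G'$ also maps onto $\Gal(F_0/F)$, the lemma follows.
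\end{proof}

\begin{lemma}\label{lem:span}
There is an integer $n_0$ such that $f(V)$ spans $\mathbb P^t$ for every $G$-stable $\Z[\zeta]$-submodule $V\subset\cG[p^\infty]$ with $\pi^{n_0}V\ne0$.
\end{lemma}

\begin{proof}
In the unit case, take $n_0=0$. In the abelian case, let $Z_n$ be the finite set of points with annihilator $(\pi^n)$ that generate a $\Z[\zeta][G]$-module whose image lies in a hyperplane. Multiplication by $\pi$ maps $Z_{n+1}$ to $Z_n$.

If the lemma is false, every $Z_n$ is nonempty, so there are $z_n\in Z_n$ with $\pi z_{n+1}=z_n$. The modules generated by the $z_n$ increase and the spans of their images stabilize, so their union is mapped into a hyperplane. The Zariski closure of this union is an algebraic subgroup of positive dimension, defined over $F$ and stable under $\zeta$. It is therefore $\cA$, which contradicts the choice of $f$.
\end{proof}

\subsection{A Liouville inequality}

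Let $\Phi\ne0$ be a multilinear form in $k$ vectors of $t+1$ variables, with integer coefficients, and let $\|\Phi\|$ be the sum of their absolute values. Let $Y=(Y_a)\in\cG^k$, and let $u_a$ be a vector representing $f(Y_a)$. We define $\ord(Y)$ as the least size of a set of indices $I$ such that $\Phi(w)\ne0$ for some $w$ with $w_a=u_a$ for all $a\notin I$. The function $\ord$ is invariant under $G$, and it is positive exactly at the zeros of $\Phi$.

In the abelian case, put
\[ h_\Phi(Y)=\log\|\Phi\|+\sum_ah(f(Y_a)). \]
In the unit case, $\Phi$ corresponds to a polynomial $\sum c_\sigma\prod_aY_a^{\sigma_a}$, where $\sigma$ runs over $\{0,1\}^k$, and we put
\[ h_\Phi(Y)=\log\|\Phi\|+\max_{g\in G}\ \max_{c_\sigma\ne0}\ \sum_a\bigl(\sigma_a-\tfrac12\bigr)\log|gY_a|. \]

\begin{lemma}\label{lem:liou}
Let $Y\in\cG^k$ be defined over a number field $K\supset F$, and let $\mu>\ord(Y)$ be real. Let $\mathcal V$ be a finite set of primes of $K$ above good primes. Assume that for each $\mathfrak r\in\mathcal V$, the point $Y$ is congruent modulo a place above $\mathfrak r$ to a point $Y^{\mathfrak r}\in\cG^k$ with $\ord(Y^{\mathfrak r})\ge\mu$. Then
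\[ \sum_{\mathfrak r\in\mathcal V}\log\mathrm N\mathfrak r\le[K:\Q]\,h_\Phi(Y). \]
If all the $Y^{\mathfrak r}$ are defined over $K$, the left-hand side may be multiplied by $\mu-\ord(Y)$.
\end{lemma}

\begin{proof}
Take the $u_a$ with coordinates in $K$, and choose $I$ and $w$ as above with $\#I=\ord(Y)$. By multilinearity, we may assume that $w_a$ is a standard basis vector for $a\in I$. Then $\xi=\Phi(w)\in K^\times$. For a place $v$, put
\[ \xi_v=|\xi|_v\prod_{a\notin I}\|u_a\|_v^{-1}, \]
using the maximum norm. This does not depend on the scaling of the $u_a$. We have $\xi_v\le1$ at the finite places and $\xi_v\le\|\Phi\|$ at the infinite ones.

At the given place above $\mathfrak r$, scale $u_a$ so that a largest coordinate is $1$, and represent $f(Y_a^{\mathfrak r})$ by the vector $u_a'$ having the same coordinate equal to $1$. Then $\delta_a=u_a-u_a'$ has norm less than $1$. Substitute $u_a=u_a'+\delta_a$ in $\xi$ for $a\notin I$ and expand. The terms involving fewer than $\mu-\#I$ of the $\delta_a$ vanish. With this scaling, $\xi$ therefore has $\mathfrak r$-adic valuation at least $1$, and at least $\mu-\#I$ if the $\delta_a$ are defined over $K$. In the abelian case, the product formula now gives both claims.

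In the unit case, take $u_a=(1,Y_a)$, which has norm $1$ at every finite place. Then $\xi$ is a unit times a subsum of $\sum c_\sigma\prod_aY_a^{\sigma_a}$. As units have norm $\pm1$, we get $\log|\mathrm N_{K/\Q}\,\xi|\le[K:\Q]h_\Phi(Y)$, and both claims follow again.
\end{proof}

\section{Heights in a configuration of twists}\label{sec3}

Let $\Pi$ be a finite set of primes and let $\cX$ be a nonempty set of square-free products of primes of $\Pi$. For an integer $b$, let $e_b:\cX\to\{0,1\}$ be the indicator function of the multiples of $b$. We denote by $\rho_j(\cX)$ the rank of the $\Z$-module spanned by the $e_b$, where $b$ runs over the products of fewer than $j$ distinct primes of $\Pi$. The goal of this section is the following result.

\begin{proposition}\label{prop:main}
Let $L$ be sufficiently large. Let $d_0\ge1$ have at most $3L$ prime factors, among them a good prime $\ell\,\|\,d_0$ with $\log\ell\ge L^2$. Let $\Pi,\cQ_1,\cQ_2,\cQ_3$ be disjoint finite sets of good primes not dividing $d_0$, with $\#\Pi\le3L$. Let $\cX$ be as above, with $k$ elements, and let $\cB\subset\cQ=\cQ_1\times\cQ_2\times\cQ_3$. Let $j$ be an integer with $2\le j\le3L$, and let $1\le H\le e^{3L}$. Assume that
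\begin{enumerate}
\item $\rho_j(\cX)\le k/L^3$,
\item $\#\cQ_s\ge\exp(kL^3)$ for $s=1,2,3$, and $\#\cB\ge e^{-kL}\#\cQ$,
\item for all $a\in\cX$ and $(q_1,q_2,q_3)\in\cB$, the group $\cG_{d_0aq_1q_2q_3}$ contains a nontorsion point of height at most $H$.
\end{enumerate}
Then $H\gg\varrho^j\log\ell$ in the abelian case, and $H\gg2^j(k/L)^{1/2}\log\ell$ in the unit case.
\end{proposition}

Note that (1) implies $k\ge L^3$. We index the coordinates of $\cG^k$ by $\cX$.

\subsection{Division points}

Let $n$ be the least multiple of $\varphi(N)$ exceeding $C_0L$, where $C_0\ge4$ is a constant to be fixed in Lemma \ref{lem:large}.

For $x=(q_1,q_2,q_3)\in\cB$, let $P_x\in\cG^k$ have as its coordinates $p$ times the points given by (3). By Lemma \ref{lem:red}, $P_x$ reduces to zero modulo $v_\ell$ and modulo each $v_{q_s}$. Any solution $R$ of $\varpi_nR=P_x$ is thus congruent to a point of $\cG[\pi^n]^k$ at each of these places. After subtracting a torsion point, we obtain $R_x\in\cG^k$ and $T_1,T_2,T_3\in\cG[\pi^n]^k$ with
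\begin{equation}\label{eq:R}
\varpi_nR_x=P_x,\qquad R_x\equiv0\bmod v_\ell,\qquad R_x\equiv T_s\bmod v_{q_s}.
\end{equation}

For $g\in G$, let $\Delta_x(g)$ be the operator multiplying the coordinate $a$ by $\chi_{d_0aq_1q_2q_3}(g)$, and define
\[ \psi_x(g)=gR_x-\Delta_x(g)R_x\in\cG[\pi^n]^k. \]
From the definition and \eqref{eq:R}, we get
\begin{gather}
\psi_x(gg')=\Delta_x(g')\psi_x(g)+g\psi_x(g'),\label{eq:cocycle}\\
gR_x\equiv\psi_x(g)\bmod v_\ell.\label{eq:conj}
\end{gather}

We attach the following data to $x$:
\begin{itemize}
\item the values of $\psi_x$ on $\Sigma$, and on the $\tau_{r,\iota}$ for the good primes $r$ that divide $d_0$ or lie in $\Pi$,
\item the values $\psi_x(\tau_{q_s,\iota})$, indexed by $(s,\iota)$,
\item the points $T_1,T_2,T_3$,
\item in the unit case, the integers $\lambda_a=\lfloor\log|P_{x,a}|\rfloor\ll H$.
\end{itemize}
There are $\exp(O(kL^2))$ possibilities for these data. Shrinking $\cB$, we may assume that they do not depend on $x\in\cB$, and that
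\begin{equation}\label{eq:beta}
\beta=\#\cB/\#\cQ\ge\exp(-O(kL^2)).
\end{equation}

Let $Z$ be the set of the $O(L)$ values in the first two items. For $r\in\Pi$, let $D_r=1-\pi e_r$ be the operator multiplying the coordinate $a$ by $\zeta$ if $r\mid a$, and by $1$ otherwise. We define $W$ as the smallest $\Z[\zeta]$-submodule of $\cG[\pi^n]^k$ that contains $Z$ and is stable under $G$ and all the $D_r$. It is stable under every $\Delta_x(g)$.

\subsection{The module $W$}

A \emph{cube} is a pair $x=(q_1,q_2,q_3)$, $x'=(q_1',q_2',q_3')$ such that the eight triples $y$ obtained by choosing $y_s=q_s$ or $y_s=q_s'$ all lie in $\cB$. We allow $q_s=q_s'$. We let $\sgn(y)$ be $1$ or $-1$ according as the number of primed choices is even or odd.

To a cube we attach the field $K$ generated over $F$ by $\cG[\pi^n]$, the eight points $R_y$, and the $N$-th roots of $d_0$, of the primes of $\Pi$, and of the $q_s$ and $q_s'$. It is Galois over $F$, its degree over $F_0$ is a power of $p$, and
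\begin{equation}\label{eq:deg}
[K:\Q]\le\exp(O(kL)).
\end{equation}
By Lemma \ref{lem:red}, a good prime can ramify in $K$ only if it divides $d_0$, lies in $\Pi$, or is one of the $q_s,q_s'$. By the same lemma, the ramification index above $\ell$ is at most $N$.

\begin{lemma}\label{lem:cube}
For all $g\in G$ and $x\in\cB$, we have $\psi_x(g)\in W$. For every cube, we have
\[ \sum_y\sgn(y)\psi_y(g)\in\pi^2W. \]
\end{lemma}

\begin{proof}
Fix a cube, taking $(x,x)$ for the first claim. The maps $\psi_y$ and $\Delta_y$ factor through the finite group $\Gal(K/F)$. By Lemma \ref{lem:gen}, we may assume that $g=g_1\cdots g_m$, where each $g_u$ lies in $\Sigma$ or is a $\tau_{r,\iota}$ for one of the primes just listed. By \eqref{eq:cocycle},
\[ \psi_y(g)=\sum_{u=1}^m\Delta_y(g_{u+1}\cdots g_m)\,g_1\cdots g_{u-1}\,\psi_y(g_u). \]
Suppose that $g_u=\tau_{q,\iota}$ with $q\in\{q_s,q_s'\}$. Then $\psi_y(g_u)$ is the element of $Z$ indexed by $(s,\iota)$ if $y_s=q$, and it is zero otherwise by Lemma \ref{lem:red}. For the other generators, $\psi_y(g_u)$ is an element of $Z$ independent of $y$. This proves the first claim, and shows that $\psi_y(g_u)$ depends on at most one coordinate of $y$.

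Now $\Delta_y(g')$ is the product of $\chi_{y_1}(g')\chi_{y_2}(g')\chi_{y_3}(g')$ and an operator independent of $y$. In each term, the alternating sum over two coordinates on which $\psi_y(g_u)$ does not depend thus produces two factors of the form $\chi_{q_s}(g')-\chi_{q_s'}(g')$. Each of them is divisible by $\pi$.
\end{proof}

\begin{lemma}\label{lem:kummer}
Let $x\in\cB$ and $w\in\pi W$. There is an element of $G$ that fixes $\cG[p^\infty]$ pointwise and maps $R_x$ to $R_x+w$.
\end{lemma}

\begin{proof}
We drop the index $x$. Let $G^\circ$ be the normal subgroup of $G$ which fixes $\cG[p^\infty]$ and on which every $\chi_d$ is trivial. The restriction of $\psi$ to $G^\circ$ is a homomorphism, and we must show that its image $W^\circ$ contains $\pi W$.

For $c\in G^\circ$ and $g\in G$, applying \eqref{eq:cocycle} to both sides of $gc=(gcg^{-1})g$ gives
\[ \psi(gcg^{-1})=\Delta(g)^{-1}g\psi(c). \]
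Taking $g=\tau_\ell$ and $g=\tau_r$ with $r\in\Pi$, we see that $W^\circ$ is stable under $\zeta$ and the $D_r$. It is then stable under every $\Delta(g)$, and hence under $G$.

Put $\tau=\tau_\ell$. By \eqref{eq:R}, the torsion point $\psi(\tau)$ reduces to zero modulo $v_\ell$, so it is zero. It follows that $\psi(g\tau)=\zeta\psi(g)$ and $\psi(\tau g)=\psi(g)$. The commutator $c=g\tau g^{-1}\tau^{-1}$ lies in $G^\circ$, and the relation $g\tau=c\cdot\tau g$ yields
\[ \Delta(\tau g)\psi(c)=-\pi\psi(g). \]
Thus $W^\circ$ contains $\pi Z$, and therefore $\pi W$.
\end{proof}

The next two lemmas say that $\pi^{n-j}W$ is small while $\pi W$ is large.

\begin{lemma}\label{lem:small}
We have $\log\#(\pi^{n-j}W)\ll k/L$.
\end{lemma}

\begin{proof}
The module $\pi^{n-j}W\subset\cG[\pi^j]^k$ is spanned over $\Z[\zeta]$ by the points $Dg\pi^{n-j}z$, where $z\in Z$, $g\in G$, and $D$ is a product of operators $D_r$. Such a $D$ is a $\Z[\zeta]$-linear combination of the operators $\pi^{\omega(b)}e_b$, where $b$ is a product of $\omega(b)$ distinct primes of $\Pi$. Those with $\omega(b)\ge j$ vanish on $\cG[\pi^j]^k$.

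Let $e$ run over a basis of the $\Z$-module defining $\rho_j(\cX)$, and let $\End(\cG[\pi^j])$ act diagonally. We obtain
\[ \pi^{n-j}W\subset\sum_{z\in Z}\sum_e e\cdot\End(\cG[\pi^j])\,\pi^{n-j}z. \]
There are $O(L\cdot k/L^3)$ summands. Each has $\exp(O(L))$ elements, since $\cG[\pi^j]$ has $O(1)$ generators and is killed by $p^j$.
\end{proof}

\begin{lemma}\label{lem:large}
If $C_0$ is large enough, no nonzero multilinear form vanishes on the image of $\pi W$ in $(\mathbb P^t)^k$.
\end{lemma}

\begin{proof}
Write $M=\#\Pi$, and let $V_a$ be the projection of $W$ to the coordinate $a$. The operator
\[ \prod_{r\in\Pi,\ r\mid a}(1-D_r)\prod_{r\in\Pi,\ r\nmid a}(D_r-\zeta) \]
acts as $\pi^M$ on the coordinate $a$ and as zero on the others. Hence $\pi W$ contains $\prod_a\pi^{M+1}V_a$. By Lemma \ref{lem:span} and multilinearity, it suffices to show that $\pi^iV_a\ne0$ for $i=M+1+n_0$.

Suppose that $\pi^iV_a=0$, and take $x\in\cB$. Then $\varpi_i$ kills the coordinate $a$ of every $\psi_x(g)$. Thus $\varpi_iR_{x,a}$ is a nontorsion point of some $\cG_d$, and it has degree at most $N$ over $F$. Northcott's theorem and \eqref{eq:div} give
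\[ 1\ll\hat h(\varpi_iR_{x,a})\ll\varrho^{3L-n}e^{3L}, \]
which is false for large $L$ once $C_0>3+3/\log\varrho$.
\end{proof}

\subsection{The auxiliary form}

Put $\mathcal H=kH$ in the abelian case and $\mathcal H=(kL)^{1/2}H$ in the unit case.

\begin{lemma}\label{lem:aux}
There is a multilinear form $\Phi\ne0$ with integer coefficients such that $\ord(T)\ge k/4$ for all $T\in\pi^{n-j}W$, and such that
\begin{equation}\label{eq:hPhi}
h_\Phi(\varpi_iU+T)\ll\varrho^{i-n}\mathcal H+k
\end{equation}
whenever $0\le i\le n$, the point $T$ is torsion, and $U$ is a sum of at most eight points $\pm R_x$.
\end{lemma}

\begin{proof}
In the abelian case, we allow all $(t+1)^k$ monomials in $\Phi$. In the unit case, we allow those $\sigma\in\{0,1\}^k$ for which
\begin{equation}\label{eq:thin}
\Bigl|\sum_a\bigl(\sigma_a-\tfrac12\bigr)\chi_a(g)\lambda_a\Bigr|\le C_1\mathcal H\qquad\text{for all }g\in G.
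\end{equation}
The vector $(\chi_a(g))_a$ takes at most $2^{3L}$ values and $\sum\lambda_a^2\ll kH^2$. By Hoeffding's inequality, at least half of the $\sigma$ satisfy \eqref{eq:thin} if $C_1$ is a large enough constant. In both cases, we have at least $(t+1)^k/2$ unknown coefficients.

Let $T\in\pi^{n-j}W$. For each $a$, complete a vector $u_a$ representing $f(T_a)$ to a basis, using standard basis vectors. The condition $\ord(T)\ge k/4$ means that $\Phi(w)=0$ whenever each $w_a$ lies in the corresponding basis and $w_a\ne u_a$ for fewer than $k/4$ indices. The number of these equations is
\[ \sum_{i<k/4}\binom kit^i\le(t+1)^ke^{-k/8}, \]
again by Hoeffding's inequality. Each of them has height at most $\sum_ah(f(T_a))\ll k$. They are defined over $F(\cG[\pi^j])$, which has degree $\exp(O(L))$. By Lemma \ref{lem:small}, Proposition \ref{prop:siegel} applies, and it provides $\Phi$ with $\log\|\Phi\|\ll k$.

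In the abelian case, \eqref{eq:hPhi} follows from \eqref{eq:div}. In the unit case, we have
\[ \log|gR_{x,a}|=\pm2^{-n}\chi_a(g)(\lambda_a+O(1)), \]
with a sign that does not depend on $a$, so \eqref{eq:hPhi} follows from \eqref{eq:thin}.
\end{proof}

\subsection{Extrapolation}

Let $\mu_i$ be the minimum of $\ord$ on $\pi^iW$.

\begin{lemma}\label{lem:extra}
There is a constant $C_2$ such that for $0\le i\le n-j-2$, one has
\[ \mu_{i+1}\ge\mu_{i+2}-C_2\,\frac{\varrho^{i-n}\mathcal H+k}{\log\ell}. \]
\end{lemma}

\begin{proof}
Denote the right-hand side by $\mu$. For a cube $(x,x')$, let $U_3=\sum_y\sgn(y)R_y$. Let $U_2$ be the part of this sum in which the third coordinate is unprimed, and let $U_1=R_x-R_{(q_1',q_2,q_3)}$. Put $U_0=R_x-T_1$. The point $U_s$ depends only on $(x,q_1',\dots,q_s')$.

\emph{Step 1: the prime $\ell$.} By \eqref{eq:conj} and Lemma \ref{lem:cube}, every conjugate of $\varpi_iU_3$ under $G$ is congruent modulo $v_\ell$ to a point of $\pi^{i+2}W$. Let $\mathfrak l$ be the prime of $F$ under $v_\ell$, and let $K$ be the field of the cube. As $W$ is stable under $G$, the point $\varpi_iU_3$ is congruent to a point of $\pi^{i+2}W$ modulo each prime $\mathfrak r$ of $K$ above $\mathfrak l$. These points are defined over $K$, and
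\[ \sum_{\mathfrak r\mid\mathfrak l}\log\mathrm N\mathfrak r\ge\frac{[K:F]}N\log\ell. \]
The second part of Lemma \ref{lem:liou} and \eqref{eq:hPhi} show that, if $C_2$ is large enough, $\ord(\varpi_iU_3)\ge\mu$ for every cube.

\emph{Step 2: the primes $q_s'$.} We record a consequence of the first part of Lemma \ref{lem:liou}.
\begin{itemize}
\item[$(*)$] Let $Y$ be one of the points $\varpi_iU_0,\varpi_iU_1,\varpi_iU_2$, or a point of $W$. Suppose that for some $s$ and at least $\beta^8\#\cQ_s/8$ primes $q\in\cQ_s$, the point $Y$ is congruent modulo $v_q$ to a point $Y'$ with $\ord(Y')\ge\mu$. Then $\ord(Y)\ge\mu$.
\end{itemize}
Indeed, there are at least $\exp(kL^3/2)$ such primes by \eqref{eq:beta}. If $\ord(Y)<\mu$, there could be at most $\exp(O(kL))$ of them, by \eqref{eq:deg} and \eqref{eq:hPhi}.

Every $R_y$ with $y_s=q_s'$ is congruent to the same point $T_s$ modulo $v_{q_s'}$. For $s=2,3$, these terms occur in $U_s$ with as many plus signs as minus signs. Together with the definition of $U_0$, this gives
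\begin{equation}\label{eq:face}
U_s\equiv U_{s-1}\bmod v_{q_s'}\qquad(s=1,2,3).
\end{equation}

By three applications of the Cauchy--Schwarz inequality, the cubes have density at least $\beta^8$ in $\cQ\times\cQ$. Now if a subset of a finite product $\Omega\times\Omega'$ has density at least $\delta$, then the elements of $\Omega$ whose fibre has density at least $\delta/2$ form a set of density at least $\delta/2$. We apply this with $\Omega'=\cQ_3$. By \eqref{eq:face} and $(*)$, we have $\ord(\varpi_iU_2)\ge\mu$ for a set of $(x,q_1',q_2')$ of density at least $\beta^8/2$.

Repeating the argument with $\cQ_2$ and then with $\cQ_1$, we obtain a set $\cB'\subset\cB$, of density at least $\beta^8/8$ in $\cQ$, such that
\[ \ord(\varpi_i(R_x-T_1))\ge\mu\qquad(x\in\cB'). \]

\emph{Step 3: the prime $q_1$.} Let $w\in\pi W$. Since $\ord$ is invariant under $G$, Lemma \ref{lem:kummer} gives
\[ \ord(\varpi_i(R_x-T_1+w))\ge\mu\qquad(x\in\cB'). \]
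By \eqref{eq:R}, this point is congruent to $\varpi_iw$ modulo $v_{q_1}$. The coordinate $q_1$ takes at least $\beta^8\#\cQ_1/8$ values on $\cB'$, so $(*)$ yields $\ord(\varpi_iw)\ge\mu$. As $\varpi_i\pi W=\pi^{i+1}W$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We have $\mu_{n-j}\ge k/4$ by Lemma \ref{lem:aux}, and $\mu_1=0$ by Lemma \ref{lem:large}. Adding the inequalities of Lemma \ref{lem:extra}, we find
\[ k\log\ell\ll\varrho^{-j}\mathcal H+kL. \]
Since $\log\ell\ge L^2$ and $L$ is large, this gives $\mathcal H\gg\varrho^jk\log\ell$, as required.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec4}

The three theorems follow from the next proposition. We set $\gamma_1=1/\log4$ and $\gamma_2=\gamma$.

\begin{proposition}\label{prop:density}
Let $\theta=0$ in the abelian case and $\theta=1/2$ in the unit case, and let $\kappa>0$. Let $\mathcal E$ be the set of $d$ for which $\cG_d$ contains a nontorsion point of height at most $(\log d)^{1+\kappa}$.
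\begin{enumerate}
\item If $\kappa<\theta+\gamma_1\log\varrho$, then $\mathcal E$ has logarithmic density zero.
\item If $\kappa<\theta+\gamma_2\log\varrho$, then $\mathcal E$ has natural density zero.
\end{enumerate}
\end{proposition}

We argue by contradiction. Suppose that part $(\nu)$ fails, where $\nu\in\{1,2\}$. There are then $\delta>0$ and arbitrarily large $X$ such that $\mathcal E(X)=\mathcal E\cap[1,X]$ satisfies
\[ \sum_{d\in\mathcal E(X)}\frac1d\ge\delta\log X\quad(\nu=1),\qquad \#\mathcal E(X)\ge\delta X\quad(\nu=2). \]
We let $X\to\infty$ through such values and write $L=\log\log X$. We fix a small $\epsilon>0$. From now on, the constants implied by $\ll$ and $\gg$ may depend on $\delta$ and $\epsilon$.

\subsection{Regular integers}

Call \emph{cell} an interval $((1+1/L)^u,(1+1/L)^{u+1}]$ with $u\in\Z$. For $1\le s\le4$, let $y_s$ be the endpoint of a cell nearest to $\exp(e^{(1-s\epsilon)L})$, and let $y_5$ be the one nearest to $\exp(e^{\epsilon L})$. Put $I_s=(y_{s+1},y_s]$.

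By Mertens' theorem, the sum of the reciprocals of the primes is $(1-5\epsilon)L+o(1)$ in $I_4$, and $\epsilon L+o(1)$ in each of $I_1,I_2,I_3$ and $(y_1,X]$. By the prime number theorem, a cell starting at $y\ge y_5$ contains $\asymp y/(L\log y)$ primes.

We say that $d$ is \emph{regular} if
\begin{itemize}
\item it has at most $2L$ distinct prime factors,
\item it has at least $(1-6\epsilon)L$ prime factors in $I_4$, and at least one in each of $I_1,I_2,I_3$ and $(y_1,X]$,
\item no cell above $y_5$ contains two of its prime factors, counted with multiplicity.
\end{itemize}

All but $o(X)$ of the integers $d\le X$ are regular. For the first two conditions, this follows from the Tur\'an--Kubilius inequality. The third fails for a proportion at most
\[ \sum_{\text{cells }J\text{ above }y_5}\Bigl(\sum_{r\in J}\frac1r\Bigr)^2\ll\sum_{r>y_5}\frac1{r\log r}=o(1), \]
where $r$ runs over primes.

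We also use the probability measure proportional to $1/d$ on the integers with no prime factor exceeding $X$. Under this measure the valuations at distinct primes are independent. Chebyshev's inequality and the last estimate show that $d$ is regular with probability $1-o(1)$.

For regular $d$ and $s=1,2,3$, we let $q_s$ be the least prime factor of $d$ in $I_s$, and $\cQ_s$ the set of primes in the cell of $q_s$. We have
\begin{equation}\label{eq:Qsize}
\#\cQ_s\ge\exp\bigl(\tfrac12e^{(1-4\epsilon)L}\bigr).
\end{equation}

\subsection{Finding a configuration}

\begin{lemma}\label{lem:config}
There exist sets $\cQ_1,\cQ_2,\cQ_3$ as above, a set $\Pi$ of at most $3L$ primes of $I_4$, a set $\cX_0$ of square-free products of primes of $\Pi$, and integers $d_0$ and $j$, with the following properties.
\begin{enumerate}
\item The integer $d_0$ has at most $2L$ prime factors, none of them in $\Pi$ or in a $\cQ_s$, and there is a prime $\ell\,\|\,d_0$ with $\ell>y_1$.
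\item We have $e^{(1-7\epsilon)L}\le\#\cX_0\le e^{(1-6\epsilon)L}$ and $(\gamma_\nu-7\epsilon)L\le j\le L$.
\item We have $\rho_j(\cX_0)\le L^{-4}\#\cX_0$.
\item For a proportion $\gg1$ of the $(a,q_1,q_2,q_3)\in\cX_0\times\cQ$, the integer $d_0aq_1q_2q_3$ lies in $\mathcal E(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof for $\nu=1$]
We use the probability measure above. Its normalizing sum is $\asymp\log X$, so the regular elements of $\mathcal E(X)$ have probability $\gg1$.

Write a regular $d$ as $d_1bq_1q_2q_3$, where $b$ is the product of its $w$ prime factors in $I_4$. Its \emph{class} is obtained by fixing $d_1$, letting $q_s$ run over $\cQ_s$, and letting $b$ run over all products of $w$ distinct primes of $I_4$. Any member of a class determines $d_1$, $w$ and the $\cQ_s$, so distinct classes are disjoint. There is therefore a class in which $\mathcal E(X)$ has conditional probability $\gg1$.

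In this class, $b,q_1,q_2,q_3$ are independent, and each $q_s$ is uniformly distributed up to a factor $1+O(1/L)$. The integer $b$ is distributed as a product of $w$ independent primes $r\in I_4$, each drawn with probability proportional to $1/r$, conditioned to be distinct.

Let $m=\lfloor(1-6\epsilon)L/\log4\rfloor\le w$, and draw $w+m$ independent primes in this way. They are distinct with probability $1-O(L^2/y_5)$. Let $d_0$ be the product of $d_1$ and the first $w-m$ of them. Let $\Pi$ consist of the last $2m$, and let $\cX_0$ be the set of products of $m$ distinct primes of $\Pi$. For each choice of $m$ positions among the last $2m$, the integer $d_0a$ has the same distribution as $d_1b$, up to $o(1)$ in total variation. The expected proportion in (4) is thus $\gg1$, and some draw of distinct primes satisfies (1) and (4).

We have $4^m/(2m+1)\le\#\cX_0\le4^m$. With $j=\lfloor(1-\epsilon)m\rfloor$, Hoeffding's inequality gives
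\[ \rho_j(\cX_0)\le\sum_{i<j}\binom{2m}i\le4^me^{-\epsilon^2m}. \]
This proves (2) and (3).
\end{proof}

\begin{proof}[Proof for $\nu=2$]
Let $m=\lfloor(1-6\epsilon)L\rfloor$. Write a regular $d$ as $d_0r_1\cdots r_mq_1q_2q_3$, where $r_1<\dots<r_m$ are its $m$ least prime factors in $I_4$. Let $J_i$ be the set of primes in the cell of $r_i$. The class of $d$ is now obtained by fixing $d_0$ and letting $r_i$ run over $J_i$ and $q_s$ over $\cQ_s$.

These classes partition the regular integers. A class that meets $[1,X]$ is contained in $[1,3X]$, since $(1+1/L)^{m+3}\le3$. Hence there is a class in which $\mathcal E(X)$ has density at least $\delta/4$.

Let $m'=\lfloor m(1-\log2)/\log(3/2)\rfloor$. Choose, uniformly and independently, a subset of $J_i$ with three elements if $i\le m'$ and with two elements otherwise. Let $\Pi$ be the union of these subsets, and let $\cX_0$ be the set of products of one prime from each. By averaging, some choice satisfies (1) and (4). We also have
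\[ \tfrac23e^m\le\#\cX_0=2^m(3/2)^{m'}\le e^m. \]
Thus (2) holds with $j=\lfloor(\gamma-\epsilon)m\rfloor$.

Mark one prime in each subset. On $\cX_0$, the functions $e_r$ attached to the primes of one subset add up to $1$, and the product of two different ones is zero. The module defining $\rho_j(\cX_0)$ is therefore spanned by the $e_b$ for which $b$ is a product of fewer than $j$ unmarked primes from different subsets. The number of these $b$ equals the number of $a\in\cX_0$ having fewer than $j$ unmarked prime factors.

For a uniformly random $a\in\cX_0$, the number of unmarked prime factors is a sum of $m$ independent Bernoulli variables, with mean $m/2+m'/6=\gamma m+O(1)$. Hoeffding's inequality gives $\rho_j(\cX_0)\ll e^{-\epsilon^2m}\#\cX_0$, which proves (3).
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Proposition \ref{prop:density}]
Take the data of Lemma \ref{lem:config}. For a proportion $\gg1$ of the $(q_1,q_2,q_3)\in\cQ$, the set
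\[ \{a\in\cX_0: d_0aq_1q_2q_3\in\mathcal E(X)\} \]
has $\gg\#\cX_0$ elements. By the pigeonhole principle, there is a set $\cX$ with $k\gg\#\cX_0$ elements which arises in this way for all the triples in a set $\cB$ of density $\gg2^{-\#\cX_0}$.

We apply Proposition \ref{prop:main} with $H=(\log X)^{1+\kappa}$, which is at most $e^{2L}$ since $\kappa<1$. Its hypothesis (1) holds because $\rho_j(\cX)\le\rho_j(\cX_0)\ll k/L^4$. Hypothesis (2) follows from \eqref{eq:Qsize} and the bounds $\#\cX_0\ll k\le e^{(1-6\epsilon)L}$. Hypothesis (3) holds by construction.

We have $\log\ell\gg e^{(1-\epsilon)L}$, $j\ge(\gamma_\nu-7\epsilon)L$ and $k\gg e^{(1-7\epsilon)L}$. Letting $X\to\infty$, we obtain
\[ 1+\kappa\ge1-\epsilon+(\gamma_\nu-7\epsilon)\log\varrho+\theta(1-7\epsilon). \]
For small enough $\epsilon$, this contradicts the assumption on $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm3}]
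We may assume that $\kappa>0$. We apply Poincar\'e's reducibility theorem with a polarization invariant under $\zeta$. It gives an isogeny over $F$, commuting with $\zeta$, from $\cA$ to a product of abelian varieties of the kind considered in Section \ref{sec2}. A nontorsion point $P\in\cA_d(F)$ has nontorsion image in the twist of one of the factors, and this image has height $\ll\hat h(P)$. Theorem \ref{thm3} follows by applying Proposition \ref{prop:density} to each factor, with a slightly larger $\kappa$. Theorem \ref{thm1} is part (1) in the case $F=\Q$ and $N=2$, where $\varrho=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The square of the fundamental unit of $\Q(\sqrt d)$ is a nontorsion element of $\cG_d$ of height $\Reg_d$. It suffices to apply the unit case of Proposition \ref{prop:density}, noting that
\[ \tfrac12+\gamma_1\log2=1,\qquad \tfrac12+\gamma_2\log2>0.93. \qedhere \]
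\end{proof}

\end{document}
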